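\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hh}{\mathfrak h}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\sH}{\mathsf H}
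\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}

\title{Integer solutions of bilinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the integer solutions of an arbitrary system of bilinear equations in an expanding box. The exponent of growth is a maximum over pairs of rational subspaces, and there is an asymptotic formula unless the count exceeds the predicted power by a logarithmic factor. For a given system, this exception arises for at most finitely many shapes of box. The proof combines Fourier analysis and homogeneous dynamics with a descent modulo auxiliary primes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $B=(B_1,\dots,B_R)$ be a tuple of bilinear forms on $\ZZ^n\times\ZZ^m$ with integer coefficients, where $n,m\ge1$. We place no restriction on the number of forms or on the singularities of the variety that they define. This paper concerns the counting function
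\[
N(X,Y)=\#\{(x,y)\in\ZZ^n\times\ZZ^m: |x|\le X,\ |y|\le Y,\ B(x,y)=0\},
\]
where $|\cdot|$ is the maximum norm. We fix the shape of the box by choosing $\theta\in(0,1)$ and putting $N_\theta(t)=N(t^\theta,t^{1-\theta})$. In particular $N(T,T)=N_{1/2}(T^2)$.

When there are many variables the circle method gives $N(X,Y)\sim cX^{n-R}Y^{m-R}$. Improving on Schindler \cite{Sch} by the method of Rydin Myerson \cite{RM}, Hochfilzer \cite{Hoch} proved this for complete intersections in which every non-trivial real combination of the forms has rank greater than $(2b+2)R$, where $b=\log X/\log Y\ge1$. Many natural systems behave quite differently. For pairs of commuting $k\times k$ matrices, Browning, Sawin and Wang \cite{BSW} showed that $N(T,T)\ll T^{k^2+2-2/(k+1)}$ and predicted the exponent $k^2+1$. This was confirmed by Chapman and Mudgal \cite{CM} for $k\le3$. Luo, Song and Zeng \cite{LSZ} have since found an asymptotic formula, with a power saving, in every reductive Lie algebra over $\QQ$. These arguments depend on the particular structure of the commutator.

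There is a simple source of solutions to any system. For subspaces $U\subseteq\QQ^n$ and $V\subseteq\QQ^m$, let $B(U,V)\subseteq\QQ^R$ be the span of the values of $B$ on $U\times V$, and put
\[
e(U,V)=\theta\dim U+(1-\theta)\dim V,\qquad r(U,V)=\dim B(U,V).
\]
The part of the box in $U\times V$ has about $t^{e(U,V)}$ integer points, on which $B$ takes $O(t^{r(U,V)})$ values. This suggests the exponent
\begin{equation}\label{eq:lambda}
\lambda=\max_{U,V}\,\bigl(e(U,V)-r(U,V)\bigr).
\end{equation}
We call a pair $(U,V)$ \emph{maximal} if it attains \eqref{eq:lambda}. Our main result holds without any hypothesis on $B$.

\begin{theorem}\label{thm:main}
For every system $B$ and every $\theta\in(0,1)$, one of the following holds as $t\to\infty$.
\begin{enumerate}
\item There is a constant $c>0$ such that $N_\theta(t)\sim c\,t^\lambda$.
\item There is a constant $C$ such that $t^\lambda\log t\ll N_\theta(t)\ll t^\lambda(\log t)^C$.
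\end{enumerate}
\end{theorem}

The second case occurs for $x_1y_1+x_2y_2$ with $\theta=\frac12$, where the count has order $t\log t$. Direct sums of this example give any positive integer power of $\log t$. The next result shows that such behaviour is exceptional.

\begin{theorem}\label{thm:walls}
If case \textup{(2)} of Theorem \ref{thm:main} holds, then there are maximal pairs $(U_1,V_1)$, $(U,V)$ and $(U_2,V_2)$ such that
\[
U_1\subseteq U\subseteq U_2,\quad V_1\supseteq V\supseteq V_2,\quad B(U_1,V_1)=B(U_2,V_2),\quad r(U,V)>r(U_1,V_1).
\]
In particular, the asymptotic formula holds if all maximal pairs have the same value of $r$. It also holds, for every $B$, unless $\theta$ is a rational number with denominator at most $n+m$.
\end{theorem}

It is often easy to find the maximal pairs. Suppose that
\begin{equation}\label{eq:ss}
\frac{n-\dim U}{n}+\frac{m-\dim V}{m}+\frac{r(U,V)}{R}\ge1\quad\text{for all $U,V$.}
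\end{equation}
By the Hilbert--Mumford criterion, this is true whenever the tensor $B$ is semistable for $\SL_n\times\SL_m\times\SL_R$.

\begin{corollary}\label{cor:ss}
If \eqref{eq:ss} holds and $\min\{n,m\}\ne2R$, then
\[
N(T,T)\sim c\,T^{\,n+m-\min\{n,m,2R\}}\quad\text{for some $c>0$.}
\]
\end{corollary}

Thus we obtain an asymptotic formula on both sides of the square-root barrier. Here are three examples for $k\times k$ integer matrices with entries in $[-T,T]$, verified in \S\ref{s:main}.
\begin{itemize}
\item For $k\ge2$ there are $\sim cT^{k^2+1}$ commuting pairs. This recovers the asymptotic formula for matrices in \cite{LSZ}, without its error term or the value of $c$.
\item For $k\ge3$ there are $\sim cT^{k(k+1)/2+1}$ commuting pairs of symmetric matrices.
\item For $k\ge2$ and $g\ge3$ the equation $[X_1,Y_1]+\dots+[X_g,Y_g]=0$ has $\sim cT^{2gk^2-2(k^2-1)}$ solutions.
\end{itemize}
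We do not obtain an error term in case (1) of Theorem \ref{thm:main}, nor the exact power of $\log t$ in case (2).

Fourier analysis expresses $N_\theta(t)$ as the mean number of short vectors in a family of lattices parametrised by $\alpha\in\RR^R/\ZZ^R$. We control this with height functions of the kind introduced by Eskin, Margulis and Mozes \cite{EMM}, which have recently been applied to systems of quadratic forms by Kim and Yeon \cite{KY}. An auxiliary prime is used in \cite{BSW}, and an average over primes in \cite{LSZ}. Here a prime $p$ serves to pass from $(t,\alpha)$ to $(t/p,p\alpha)$. Since the count does not depend on $p$, we may choose $p$ so that the relevant sublattices have good reduction, and this is why only rational subspaces appear in \eqref{eq:lambda}. The descent loses a power of $\log t$. We remove the loss by applying the non-divergence theorem of Kleinbock and Margulis \cite{KM} in tensor representations, which also yields the dichotomy. The role of rational subspaces in that step is familiar from work of Aka, Breuillard, Rosenzweig and de Saxc\'e \cite{ABRS} on Diophantine exponents. The major arcs are neighbourhoods of torsion cosets of subtori, and their contribution converges by Ratner's theory, in the form given by Mozes and Shah \cite{MS}.

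\section{Background on lattices}\label{s:lattices}

Put $d=n+m$ and $\TT=\RR^R/\ZZ^R$, and write $|\cS|$ for the Haar measure of $\cS\subseteq\TT$. We always have $t\ge1$. The letters $c,C$ denote positive constants that may change from line to line. Unless stated otherwise, these and all implied constants depend only on $B$ and $\theta$.

We use the following standard facts \cite{Cas}. A Euclidean lattice with successive minima $s_1\le\dots\le s_d$ has a basis of lengths $\asymp s_i$ which is nearly orthogonal, in the sense that the product of the lengths is comparable to the covolume. The number of lattice points in a fixed ball about $0$ is $\asymp\prod_i\max\{1,1/s_i\}$. This is also comparable to the largest reciprocal covolume of a sublattice, where the zero sublattice has covolume $1$. For the sublattices cut out by rational subspaces $E,E'$ we have \cite[\S5]{EMM}
\begin{equation}\label{eq:submod}
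\covol(E\cap E')\covol(E+E')\le\covol(E)\covol(E').
\end{equation}

We need two results from homogeneous dynamics. The first follows from \cite[Theorem 5.2 and Proposition 3.2]{KM} on rescaling.

\begin{proposition}\label{p:KM}
Let $f\colon\RR^s\to\GL_N(\RR)$ be polynomial of degree at most $D$, and let $\varrho>0$. Suppose that $\sup_{z\in[0,1]^s}\covol(f(z)\Gamma)\ge\varrho^{\operatorname{rk}\Gamma}$ for every non-zero primitive sublattice $\Gamma\subseteq\ZZ^N$. Then the set of $z\in[0,1]^s$ for which $f(z)\ZZ^N$ has a non-zero vector of length at most $\eps\varrho$ has measure $O(\eps^c)$. The constants depend only on $s,N,D$.
\end{proposition}

The second combines \cite[Theorem 1.1]{MS} with \cite[Proposition 3.2]{Shah}.

\begin{proposition}\label{p:MS}
Let $G=\SL_N(\RR)$ and $\Gamma=\SL_N(\ZZ)$. Let $\mu_i$ be probability measures on $G/\Gamma$, each invariant and ergodic for a unipotent one-parameter subgroup, which converge to a probability measure $\mu$. Then there are a connected $\QQ$-subgroup $\sH$ with no non-trivial $\QQ$-characters, and elements $a_i\to a$ of $G$, with the following properties. The measure $\mu$ is the invariant probability measure on the closed orbit $a\sH(\RR)^0\Gamma/\Gamma$, and $\mu_i$ is supported on $a_i\sH(\RR)^0\Gamma/\Gamma$ for large $i$.
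\end{proposition}

For $\alpha\in\RR^R$, define the matrix $M(\alpha)$ by $\alpha\cdot B(x,y)=y\cdot M(\alpha)x$. On $\RR^n\oplus\RR^m$ put
\[
\tau_\alpha(x,z)=(x,z-M(\alpha)x),\qquad g_t(x,z)=(t^{-\theta}x,t^{1-\theta}z),
\]
so that $g_t\tau_\alpha=\tau_{t\alpha}g_t$. The lattice $\Lambda_t(\alpha)=g_t\tau_\alpha\ZZ^d$ depends only on $\alpha\in\TT$. For a subspace $E\subseteq\QQ^d$ of dimension $k$, let $\xi_E\in\bigwedge^k\ZZ^d$ be its primitive Pl\"ucker vector, and put
\[
\phi_t(E,\alpha)=\frac{t^{(1-\theta)m}}{\|g_t\tau_\alpha\xi_E\|},\qquad \phi_t(\alpha)=\max_E\phi_t(E,\alpha).
\]
We define the \emph{mass} of a set $\cS\subseteq\TT$ to be
\[
\mm_t(\cS)=t^{-\lambda}\int_\cS\phi_t(\alpha)\,d\alpha .
\]

Let $U=U_E$ be the projection of $E$ to $\QQ^n$, and let $V=V_E$ be the orthogonal complement of $\{z:(0,z)\in E\}$. We write $e(E)$ and $r(E)$ for $e(U,V)$ and $r(U,V)$, and $U_\ZZ,V_\ZZ$ for the lattices of integer points. There is a well-defined bilinear form $b_E$ on $U\times V$, given by $b_E(x,y)=y\cdot z$ whenever $(x,z)\in E$. Applying $\tau_\alpha$ to $E$ preserves $U,V$ and replaces $b_E$ by $b_E-\alpha\cdot B$. The projection of $E\cap\ZZ^d$ to $U_\ZZ$ is $\{x\in U_\ZZ:b_E(x,V_\ZZ)\subseteq\ZZ\}$, and we denote its index by $j_E$.

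\begin{lemma}\label{l:height}
Let $\Delta$ be the matrix of $b_E-\alpha\cdot B$ in orthonormal bases of $U_\RR$ and $V_\RR$. Then $\phi_t(E,\alpha)=t^{e(E)}/H_t(E,\alpha)$, where
\[
H_t(E,\alpha)=j_E\,\|\xi_U\|\,\|\xi_V\|\det(1+t^2\Delta^{\mathsf T}\Delta)^{1/2}\ge1 .
\]
In particular $1\le\phi_t(\alpha)\le t^d$.
\end{lemma}

\begin{proof}
The lattice $g_t\tau_\alpha(E\cap\ZZ^d)$ meets $0\oplus\RR^m$ in a lattice of covolume $t^{(1-\theta)(m-\dim V)}\|\xi_V\|$. Its projection orthogonal to that lattice is the image of a sublattice of index $j_E$ in $U_\ZZ$ under $x\mapsto t^{-\theta}(x,t\Delta x)$. Multiplying the two covolumes gives the formula. The bound $\phi_t\ge1$ comes from $E=0$.
\end{proof}

The following estimate will be proved in \S\ref{s:descent}, using nothing from \S\S\ref{s:arcs}--\ref{s:main}.

\begin{theorem}\label{thm:log}
For every $B$ and $\theta$ we have $\mm_t(\TT)\ll(\log2t)^C$.
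\end{theorem}

\section{Major arcs and rational subtori}\label{s:arcs}

We say that $b_E$ \emph{lies in the pencil} if it is the restriction of $\alpha\cdot B$ to $U_E\times V_E$ for some $\alpha\in\QQ^R$. We call $E$ \emph{critical} if $(U_E,V_E)$ is maximal and $b_E$ lies in the pencil. This property is preserved by $\tau_\alpha$ for rational $\alpha$, and $U\oplus V^\perp$ is critical for any maximal pair $(U,V)$. Let $\psi_r(\alpha)$ be the largest value of $\phi_t(E,\alpha)$ over critical $E$ with $r(E)=r$, or $0$ if there are none. For $h\ge2$ put
\[
\cN_r(t,h)=\{\alpha\in\TT:\psi_r(\alpha)\ge t^{\lambda+r}/h\}.
\]

Let $E$ be critical and let $W=B(U_E,V_E)$. The solutions $\alpha'$ of $\alpha'\cdot B=b_E$ on $U_E\times V_E$ form an affine space parallel to $W^\perp$. Its image $\cC_E\subseteq\TT$ is a torsion coset of a subtorus of codimension $r(E)$. For $\beta\in W_\RR$, the quantity $H_t(E,\alpha'+\beta/t)$ depends only on $E$ and $\beta$. Let $D_\cC(h)$ be the set of $\beta$ for which it is at most $h$ for some critical $E$ with $\cC_E=\cC$. Then $\cN_r(t,h)$ is the union of the \emph{tubes} $\cC+t^{-1}D_\cC(h)$, taken over cosets of codimension $r$. Summing over the same cosets, we put
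\[
\Sigma_r(h)=\sum_\cC\vol(\cC)\vol(D_\cC(h)).
\]

\begin{lemma}\label{l:tubes}
There are $O(h^C)$ cosets $\cC$ with $D_\cC(h)\ne\emptyset$. Each has volume $O(h^C)$ and contains a rational point of denominator $O(h^C)$, and $|\beta|\ll h^C$ on $D_\cC(h)$. We have $|\cN_r(t,h)|\le t^{-r}\Sigma_r(h)$ for all $t$.

Suppose that $t\ge h^C$. Then a tube of codimension $r$ meets any other tube of codimension at least $r$ in measure $O(h^Ct^{-r-1})$, and
\[
|\cN_r(t,h)|=t^{-r}\Sigma_r(h)+O(h^Ct^{-r-1}).
\]
\end{lemma}

\begin{proof}
If $H_t(E,\alpha)\le h$ then $j_E\le h$, and $U_\ZZ,V_\ZZ$ have bases of length $O(h)$. Hence $W\cap\ZZ^R$ has a basis $w_1,\dots,w_r$ of length $O(h^C)$. By Cramer's rule, $\cC_E$ is given by congruences $w_i\cdot\alpha\equiv c_i\pmod1$, with rational $c_i$ of denominator $O(h^C)$. Lemma \ref{l:height} also gives $|w_i\cdot\beta|\ll h^C$. This proves the first part, the last assertion being a union bound.

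For $t\ge h^C$ the tubes are embedded in $\TT$, and those around distinct parallel cosets are disjoint. In the remaining case, a point of the intersection satisfies $r+1$ independent congruences to within $O(h^C/t)$. The second part follows.
\end{proof}

Now fix a maximal pair, with $W=B(U,V)$ of dimension $r$, and let $A=W^\perp\subseteq\RR^R$. Probabilities will refer to the uniform measure on a fundamental parallelepiped $\cP$ for $A\cap\ZZ^R$. For $\alpha\in A$ and $0\le k\le d$, consider the operator
\[
\rho_t(\alpha)=t^{\lambda+r-(1-\theta)m}\,{\textstyle\bigwedge^k}(g_t\tau_\alpha),
\]
so that $\|\rho_t(\alpha)\xi_E\|=t^{\lambda+r}/\phi_t(E,\alpha)$. It also acts on $\cV=(\bigwedge^k\QQ^d)^{\otimes D}$ and on the exterior powers of $\cV$, which carry their standard lattices and norms. Constants may depend on $D$, which will always be bounded.

\begin{lemma}\label{l:fixed}
Let $\zeta$ be an integer vector in an exterior power of $\cV$. Either $\zeta$ is fixed by $\rho_t(\alpha)$ for all $t$ and all $\alpha\in A$, or $\sup_{\alpha\in\cP}\|\rho_t(\alpha)\zeta\|\gg t^c$ for all $t$. The constants are independent of $A$.
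\end{lemma}

\begin{proof}
The space is a sum of coordinate subspaces on which $\rho_t(0)$ acts by $t^w$, where the weights $w$ lie in a finite set independent of $A$. Let $J$ be the rational subspace of vectors $\zeta$ such that $\tau_\alpha\zeta$ has no component of positive weight for any $\alpha\in A$. If $\zeta\notin J$, then some coordinate of $\tau_\alpha\zeta$ of positive weight is a non-zero integer polynomial of bounded degree in the coordinates on $\cP$. This gives the second alternative.

The space $J$ is invariant under every $\rho_t(\alpha)$, and its weights are non-positive. Suppose that one is negative. Then the image of the lattice in $J$ has covolume $\ll t^{-c}$ for every $\alpha\in A$, and so contains a non-zero vector whose length is at most a negative power of $t$. To rule this out, we allow constants to depend on $A$ and apply Theorem \ref{thm:log} to the forms $a\cdot B$, where $a$ runs over a basis of $A\cap\ZZ^R$. This system has exponent at most $\lambda+r$. Hence for each $t$ there is an $\alpha\in A$ with $\phi_t(\alpha)\ll t^{\lambda+r}(\log2t)^C$. A nearly orthogonal basis of $\Lambda_t(\alpha)$ induces one in each tensor construction. It follows that all non-zero integer vectors have image of length $\gg(\log2t)^{-C}$, a contradiction.

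Thus $J$ has weight $0$. Since $\tau_\alpha-1$ raises weights, $J$ is fixed pointwise.
\end{proof}

We call a rational subspace $\cU\subseteq\cV$ \emph{neutral} if its Pl\"ucker vector is fixed by all the $\rho_t(\alpha)$. For each integer form $G$ of degree $D$ on $\bigwedge^k\ZZ^d$, fix an integer linear form $\ell_G$ on $\cV$ with $\ell_G(\xi^{\otimes D})=G(\xi)$. We say that $G$ \emph{annihilates} $\cU$ if $\ell_G$ does.

\begin{lemma}\label{l:nonconc}
Let $\cG$ be a finite set of such forms, let $H\ge1$, and let $q\le t^c$ be a positive integer. There is a neutral subspace $\cU$, annihilated by $\cG$, for which the following holds with probability $1-O(H^Cq^{-c})$. If $\xi\in\bigwedge^k\ZZ^d$ satisfies $\|\rho_t(\alpha)\xi\|\le H$ and $q\mid G(\xi)$ for all $G\in\cG$, then $\xi^{\otimes D}\in\cU$. The constants may depend on $\cG$, but not on $A$.
\end{lemma}

\begin{proof}
We may assume that $q$ is large. Let $\Gamma$ be the lattice of integer vectors in $\cV$ at which every $\ell_G$ is divisible by $q$. Put $N=\dim\cV$ and $\varrho=q^{1/(N+1)}$. Choose a rational subspace $\cU$ to minimise
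\[
\varrho^{-\dim\cU}\sup_{\alpha\in\cP}\covol\bigl(\rho_t(\alpha)(\Gamma\cap\cU)\bigr).
\]
Comparison with $\cU=0$ shows that the supremum is at most $\varrho^N$. By Lemma \ref{l:fixed}, $\cU$ is neutral, so the covolume equals that of $\Gamma\cap\cU$ for all $\alpha$. If some $\ell_G$ were non-zero on $\cU$, this covolume would be $\gg q$. Hence $\cG$ annihilates $\cU$.

By minimality, the image of $\Gamma$ in $\cV/\cU$ satisfies the hypothesis of Proposition \ref{p:KM}. Any $\xi$ as in the statement with $\xi^{\otimes D}\notin\cU$ gives a non-zero vector of length at most $H^D$ in the quotient. This has probability $O((H^D/\varrho)^c)$.
\end{proof}

We record how to apply this on a tube. Each $\alpha\in\cN_r(t,h)$ has the form $\alpha_0+\alpha_1+\beta/t$. Here $A$ and $\alpha_0$ range over $O(h^C)$ possibilities, $\alpha_0$ has denominator $q_0\ll h^C$, and we have $\alpha_1\in\cP$ and $|\beta|\ll h^C$. Since $g_t\tau_\alpha=\tau_\beta g_t\tau_{\alpha_1}\tau_{\alpha_0}$, any $E$ with $\phi_t(E,\alpha)\ge t^{\lambda+r}/h^2$ gives an integer vector
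\begin{equation}\label{eq:twist}
\xi=q_0^d\,\tau_{\alpha_0}\xi_E\quad\text{with}\quad\|\rho_t(\alpha_1)\xi\|\ll h^C.
\end{equation}
A set of $\alpha_1$ of probability $\eps$ accounts for a set of $\alpha$ of measure $O(\eps h^Ct^{-r})$.

We next describe $\Lambda_t$ on a fixed coset. Until the end of Lemma \ref{l:res}, constants may depend on $A$ and on a fixed $\alpha_0\in\QQ^R$. Call $E\subseteq\QQ^d$ \emph{stationary} if $\xi_E$ is fixed by all the $\rho_t(\alpha)$. This means that $E=U'\oplus V'^\perp$, with $B(U',V')\subseteq W$ and $e(U',V')=\lambda+r$. By \eqref{eq:lambda}, such a pair is maximal and has $B(U',V')=W$.

Subspaces $U'\oplus V'^\perp$ with $B(U',V')\subseteq W$ are closed under sum and intersection. They satisfy $e(E)\le\lambda+r$ and $e(E\cap E')+e(E+E')=e(E)+e(E')$. Hence there is a smallest stationary subspace $E_1$ and a largest one $E_2$. For $\alpha\in\cP$, let $\Lambda^1,\Lambda^2,\Lambda^3$ be the lattices induced by $\Lambda_t(\alpha_0+\alpha)$ on the real spaces attached to $E_1$, $E_2/E_1$ and $\QQ^d/E_2$.

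\begin{lemma}\label{l:three}
The covolume of $\Lambda^1$ is a constant multiple of $t^{(1-\theta)m-\lambda-r}$. As $t\to\infty$, the largest minimum of $\Lambda^1$ tends to $0$ and the least minimum of $\Lambda^3$ tends to $\infty$, in probability. The lattice $\Lambda^2$ has constant covolume, and its laws $\mu_t$ form a tight family.
\end{lemma}

\begin{proof}
The assertions about covolumes hold because $E_1$ and $E_2$ are stationary. Consider the sublattice $g_t\tau_\alpha(E\cap\tau_{\alpha_0}\ZZ^d)$, for any rational $E$. By Lemma \ref{l:fixed}, the supremum over $\alpha$ of its covolume divided by $\covol\Lambda^1$ is $\gg1$. It is $\gg t^c$ if $E\subsetneq E_1$ or $E\supsetneq E_2$. We now apply Proposition \ref{p:KM} to $\Lambda^2$ with $\varrho\asymp1$, and to $\Lambda^3$ and the dual of $\Lambda^1$ with $\varrho$ a small power of $t$.
\end{proof}

For $f\in C_c(\RR^d)$ put
\begin{equation}\label{eq:S}
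S_t(\alpha)=t^{(1-\theta)m}\sum_{v\in\Lambda_t(\alpha)}f(v),
\end{equation}
so that $S_t(\alpha)\ll_f\phi_t(\alpha)$.

\begin{lemma}\label{l:law}
For fixed $\beta\in\RR^R$ and random $\alpha\in\cP$, the quantity $t^{-\lambda-r}S_t(\alpha_0+\alpha+\beta/t)$ converges in distribution as $t\to\infty$.
\end{lemma}

\begin{proof}
Replacing $f$ by $f\circ\tau_\beta$, we may take $\beta=0$. Let $f_2$ be the function on $(E_2/E_1)_\RR$ obtained by integrating $f$ along $E_1$. By Lemma \ref{l:three}, our quantity is a constant multiple of $\sum_{v\in\Lambda^2}f_2(v)$, up to an error tending to $0$ in probability. This sum is continuous in $\Lambda^2$, so it suffices to show that $\mu_t$ converges.

Let $G$ be the special linear group of $(E_2/E_1)_\RR$, and let $\Gamma$ be the stabiliser of the lattice induced by $\tau_{\alpha_0}\ZZ^d$. Then $g_t$ and $\mathsf U=\{\tau_\alpha:\alpha\in A\}$ act through $G$, and $\mu_t$ is the $\mathsf U$-invariant probability measure on the torus $g_t\mathsf U\Gamma/\Gamma$. Let $\mu=\lim\mu_{t_i}$ be a limit with $t_i\to\infty$, and apply Proposition \ref{p:MS}.

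By Chevalley's theorem, $\sH$ is the stabiliser of a rational vector $\zeta$ in a representation of $G$ defined over $\QQ$. For each large $i$ there is a $\gamma_i\in\Gamma$ such that $g_{t_i}u\gamma_i^{-1}\zeta=a_i\zeta$ for a set of $u\in\mathsf U$ of positive measure, and hence for all $u$. Thus $\zeta_i=\gamma_i^{-1}\zeta$ is fixed by $\mathsf U$, and $g_{t_i}\zeta_i$ is bounded.

The components of $\zeta_i$ in the weight spaces of $g_t$ are also fixed by $\mathsf U$, and they lie in a fixed lattice. A non-zero component of negative weight would contradict tightness. The components of positive weight vanish for large $i$, by boundedness. For such an $i$, both $g_t$ and $\mathsf U$ lie in $\gamma_i^{-1}\sH(\RR)^0\gamma_i$. Therefore every $\mu_t$ is supported on the closed orbit of this group through the identity coset. That orbit is connected, and it contains the support of $\mu$, which is a closed submanifold of the same dimension. The two are therefore equal.

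It follows that the support of any limit contains that of any other. A homogeneous measure for a connected group is determined by its support, so the limit is unique.
\end{proof}

We can now identify the source of logarithms. The critical subspaces with given dimension $k$ and given $r(E)$ form a constructible subset of a Grassmannian. We write it once and for all as a finite union of \emph{pieces}
\[
\{E:G(\xi_E)=0\text{ for all }G\in\cG,\ G_0(\xi_E)\ne0\},
\]
where $\cG\cup\{G_0\}$ is a finite set of integer forms of a common degree $D$. We call $(B,\theta)$ \emph{resonant} if the following exist: a space $A$ as above, of codimension $r$; a member $E$ of a piece, with $r(E)>r$; and a neutral subspace $\cU$ which contains $\xi_E^{\otimes D}$ and is annihilated by the set $\cG$ of that piece.

\begin{lemma}\label{l:res}
Suppose that $(B,\theta)$ is resonant, and put $r'=r(E)$. Then $E_1\subseteq E\subseteq E_2$, and $\Sigma_{r'}(h)\gg h$ for all large $h$.
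\end{lemma}

\begin{proof}
We take $\alpha_0=0$ and put $\cV_0=(\xi_{E_1}\wedge\bigwedge^{k-\dim E_1}E_2)^{\otimes D}$. By Lemma \ref{l:three}, there are $\alpha$ and arbitrarily large $t$ for which $\Lambda_t(\alpha)$ has a nearly orthogonal basis, adapted to $E_1\subseteq E_2$, whose three parts have lengths $o(1)$, $\asymp1$ and tending to $\infty$. Under $\rho_t(\alpha)$, all non-zero integer vectors in $\cV$ then have length $\gg1$, and those outside $\cV_0$ have length tending to $\infty$. A neutral subspace has constant covolume, so it is spanned by vectors of bounded length and lies in $\cV_0$. In particular $\xi_E^{\otimes D}\in\cV_0$, whence $E_1\subseteq E\subseteq E_2$.

Let $G$ and $\Gamma$ be as in the previous proof. The group $G$ acts on $\cV_0$, and $\rho_t(\alpha)$ acts as the element $g_t\tau_\alpha$. Let $\sH\subseteq G$ be the subgroup fixing the Pl\"ucker vectors of all neutral subspaces. It is the stabiliser of a single rational vector, so $\sH/(\sH\cap\Gamma)$ embeds in $G/\Gamma$ as a closed subset. By tightness, with probability at least $\frac12$ we can write $g_t\tau_\alpha=a\gamma$, with $a$ in a fixed compact subset of $\sH$ and $\gamma\in\sH\cap\Gamma$.

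Let $E'$ be the subspace with $E'/E_1=\gamma^{-1}(E/E_1)$. Then $\|\rho_t(\alpha)\xi_{E'}\|\ll1$ and $\xi_{E'}^{\otimes D}\in\cU$, so every form in $\cG$ vanishes at $\xi_{E'}$. Apply Lemma \ref{l:nonconc} to $\{G_0\}$ with $q\asymp t^c$. Outside an event of probability $o(1)$, the equation $G_0(\xi_{E'})=0$ would put $\xi_{E'}^{\otimes D}$ in a neutral subspace annihilated by $G_0$. That subspace is invariant under $\gamma$, so we would get $G_0(\xi_E)=0$, which is false.

Hence, with probability at least $\frac13$, the subspace $E'$ lies in the same piece as $E$. It is then critical with $r(E')=r'$, and $\phi_t(E',\alpha+\beta/t)\gg t^{\lambda+r}$ for $|\beta|\le1$. This gives $|\cN_{r'}(t,Ct^{r'-r})|\gg t^{-r}$ for all large $t$. By Lemma \ref{l:tubes} we obtain $\Sigma_{r'}(Ct^{r'-r})\gg t^{r'-r}$, as required.
\end{proof}

\begin{lemma}\label{l:nonres}
Suppose that $(B,\theta)$ is not resonant, and let $r'>r$. The set of $\alpha\in\cN_r(t,h)$ with $\psi_{r'}(\alpha)\ge t^{\lambda+r}/h$ has measure $O(h^Ct^{-r-c})$.
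\end{lemma}

\begin{proof}
Such an $\alpha$ gives a vector $\xi$ as in \eqref{eq:twist}. It is a multiple of the Pl\"ucker vector of the critical subspace $\tau_{\alpha_0}E$, which lies in one of finitely many pieces. Apply Lemma \ref{l:nonconc} to the set $\cG$ of each piece, with $q\asymp t^c$. Unless $\alpha_1$ lies in a set of probability $O(h^Ct^{-c})$, we obtain a resonance.
\end{proof}

\section{Fourier analysis and proof of the main result}\label{s:main}

Define the \emph{complexity} of $\alpha\in\TT$ by
\[
\hh_t(\alpha)=\min_{E\text{ critical}}\max\Bigl\{H_t(E,\alpha),\ \frac{\phi_t(\alpha)}{\phi_t(E,\alpha)}\Bigr\}.
\]
If $\hh_t(\alpha)\le h$, then for some $r$ we have
\begin{equation}\label{eq:low}
\alpha\in\cN_r(t,h)\quad\text{and}\quad\phi_t(\alpha)\le ht^{\lambda+r}.
\end{equation}
The following is our minor arc estimate. Its proof is given in \S\ref{s:descent}.

\begin{theorem}\label{thm:tight}
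If $(B,\theta)$ is not resonant, then $\mm_t(\TT)\ll1$ and
\[
\mm_t\{\hh_t>h\}\ll h^{-c}+t^{-c}\qquad(h\ge2).
\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:walls}]
Write $X=t^\theta$ and $Y=t^{1-\theta}$. Covering by small boxes and taking differences, first in $x$ and then in $y$, we have
\begin{equation}\label{eq:cover}
N(L_1X,L_2Y)\ll L_1^nL_2^mN(X,Y)\qquad(L_1,L_2\ge1).
\end{equation}
Take $f(x,z)=\omega_1(x)\hat\omega_2(z)$ in \eqref{eq:S}, where $\omega_1$ and the Fourier transform $\hat\omega_2$ are smooth and compactly supported. Poisson summation in $z$ and orthogonality give
\begin{equation}\label{eq:poisson}
\int_\TT S_t(\alpha)\,d\alpha=\sum_{B(x,y)=0}\omega_1(x/X)\,\omega_2(y/Y).
\end{equation}
We may choose $\omega_1,\omega_2$ to be non-negative and at least $1$ on the unit cubes. Alternatively, we may choose $\omega_1,\hat\omega_2$ in this way, and then $S_t\gg\phi_t$. Using \eqref{eq:cover} for the second choice, we conclude that
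\[
N_\theta(t)\asymp t^\lambda\mm_t(\TT).
\]
A single tube shows that $\mm_t(\TT)\gg1$, and Theorem \ref{thm:log} gives $\mm_t(\TT)\ll(\log2t)^C$.

Suppose that $(B,\theta)$ is resonant. Summing over powers of two $h\le t^c$, Lemmas \ref{l:tubes} and \ref{l:res} give
\[
\mm_t(\TT)\ge t^{-\lambda}\int_\TT\psi_{r'}\gg\sum_h\frac{t^{r'}|\cN_{r'}(t,h)|}{h}\gg\log t.
\]
This is case (2) of Theorem \ref{thm:main}. The subspaces $E_1\subseteq E\subseteq E_2$ provide the three pairs in Theorem \ref{thm:walls}. The outer pairs are distinct and have the same value of $e$, so that
\[
\theta(\dim U_2-\dim U_1)=(1-\theta)(\dim V_1-\dim V_2).
\]
This forces $\theta$ to be rational with denominator at most $d$.

Now suppose that $(B,\theta)$ is not resonant. We claim that $t^{-\lambda}\int S_t$ converges for each $f\in C_c(\RR^d)$. Given $\eps>0$, choose $h$ so that $\mm_t\{\hh_t>h\}<\eps$ for large $t$. Let $\cT_\cC=\cC+t^{-1}D_\cC(h)$ run over the finitely many non-empty tubes, and write $r$ for the codimension of $\cC$. Choose a bounded continuous function $\chi$ with $|\chi(z)|\le|z|$, such that $\chi(z)=z$ when $|z|$ is at most a large multiple of $h$.

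Remove from each $\cT_\cC$ its intersections with the other tubes of codimension at least $r$. By Lemma \ref{l:tubes} this removes measure $o(t^{-r})$, and the remaining sets are disjoint. By \eqref{eq:low}, apart from a set of mass $\eps+o(1)$, each $\alpha$ lies in one of these sets and satisfies $S_t=t^{\lambda+r}\chi(t^{-\lambda-r}S_t)$ there. Since $S_t\ll\phi_t$ everywhere, it follows that
\[
t^{-\lambda}\int_\TT S_t=\sum_\cC t^r\int_{\cT_\cC}\chi(t^{-\lambda-r}S_t)+O(\eps)+o(1).
\]
Each term on the right converges, by Lemma \ref{l:law} and bounded convergence in $\beta$. As $\eps$ is arbitrary, the claim follows.

Let $\nu_t$ be the measure giving weight $t^{-\lambda}$ to $(x/X,y/Y)$ for each solution $(x,y)$. By Theorem \ref{thm:tight} and \eqref{eq:cover}, these measures have uniformly polynomial growth. They converge on the test functions in \eqref{eq:poisson}, which span a dense subspace of the Schwartz space. Hence they converge vaguely to a measure $\nu$. This limit is homogeneous under the dilations $(x,y)\mapsto(s^\theta x,s^{1-\theta}y)$. The dilates of the boundary of the unit cube are disjoint, so that boundary is $\nu$-null. Therefore $t^{-\lambda}N_\theta(t)$ converges, and the limit is positive since $\mm_t(\TT)\gg1$.
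\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ss}]
Take $\theta=\frac12$ and put $\kappa=\min\{n,m,2R\}$. If $U,V$ have codimensions $a,b$, then \eqref{eq:ss} gives
\[
n+m-2(e-r)=a+b+2r\ge\kappa\Bigl(\frac an+\frac bm+\frac rR\Bigr)\ge\kappa.
\]
Equality holds for one of $(0,\QQ^m)$, $(\QQ^n,0)$ and $(\QQ^n,\QQ^m)$. If $\kappa<2R$ then equality forces $r=0$, and if $\kappa<\min\{n,m\}$ it forces $a=b=0$. In either case all maximal pairs have the same $r$, and Theorem \ref{thm:walls} applies.
\end{proof}

It remains to check the examples in the introduction. Suppose that there are inner products on the three spaces for which each of the three flattenings of $B$ has scalar Gram matrix. In any orthonormal bases, the slices of $B$ then have squared norms $\|B\|^2/n$, $\|B\|^2/m$ and $\|B\|^2/R$. Choose bases adapted to $U$, $V$ and $B(U,V)$. Every non-zero coefficient lies in one of $n-\dim U$, $m-\dim V$ or $r(U,V)$ slices, and \eqref{eq:ss} follows.

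By Schur's lemma for the unitary group, this applies to a sum of $g$ commutators of trace-zero matrices. Here $n=m=g(k^2-1)$ and $R=k^2-1$, so we need only $g\ne2$. Using the orthogonal group, it applies to the commutator of trace-zero symmetric matrices. Here $n=m=\frac12k(k+1)-1$ and $R=\frac12k(k-1)$, so that $n<2R$ for $k\ge3$. Finally, scalar matrices do not affect $B$. Allowing them enlarges each maximal pair by the scalars and leaves its value of $r$ unchanged.

\section{Descent by an auxiliary prime}\label{s:descent}

In this section we prove Theorems \ref{thm:log} and \ref{thm:tight}. Fix $\gamma\in(0,1]$ such that $e-r\le\lambda-\gamma$ for every pair that is not maximal. We begin by describing the primes of bad reduction for a subspace.

\begin{lemma}\label{l:disc}
To each $E$ we can attach an integer form $G$, from a fixed finite set, such that $\dd(E)=|G(\xi_E)|$ is non-zero and $G(\tau_\alpha\xi_E)=G(\xi_E)$ for all real $\alpha$. We have $\dd(\tau_aE)=\dd(E)$ for $a\in\ZZ^R$, and
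\begin{equation}\label{eq:discsize}
\dd(E)\ll H_t(E,\alpha)^C\quad\text{for all $t,\alpha$.}
\end{equation}
If $p\nmid\dd(E)$, then the following hold on $U_\ZZ\times V_\ZZ$.
\begin{enumerate}
\item We have $p\nmid j_E$, so that $b_E$ is $p$-integral.
\item The forms $B_i$ span a space of dimension $r(E)$ modulo $p$.
\item If $b_E$ is not in the pencil, then it is not a combination of the $B_i$ modulo $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=\dim U$, and let $\xi^{(i)}$ be the component of $\xi_E$ in $\bigwedge^i\ZZ^n\otimes\bigwedge^{k-i}\ZZ^m$. Then $\xi^{(i)}=0$ for $i>u$, and $\xi^{(u)}=\pm j_E\,\xi_U\otimes\xi_{V^\perp}$ is unchanged by $\tau_\alpha$. The contractions $x_I$ of $\xi_U$ by coordinate $(u-1)$-covectors generate $U_\ZZ$. The coordinates of $z\wedge\xi_{V^\perp}$ are linear forms $y_J\cdot z$, and the $y_J$ generate $V_\ZZ$.

Form the matrix with columns indexed by $(I,J)$ and with rows $j_EB_i(x_I,y_J)$ and $j_Eb_E(x_I,y_J)$. Its first $R$ rows are linear in $\xi^{(u)}$, and its last row consists of the coordinates of $\xi^{(u-1)}$, up to sign. Let $G$ be the product of a non-zero coordinate of $\xi^{(u)}$, a non-zero minor of order $r(E)$ in the first $R$ rows, and, if $b_E$ is not in the pencil, a non-zero minor of order $r(E)+1$. In each case we take the first available choice in a fixed ordering.

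The operator $\tau_\alpha$ adds a combination of the first $R$ rows to the last one, and so preserves these minors. Properties (1)--(3) are now clear. The bound \eqref{eq:discsize} holds because $\|\tau_\alpha\xi_E\|=H_1(E,\alpha)\le H_t(E,\alpha)$.
\end{proof}

For a prime $p$, put $D_p(x,z)=(x,pz)$. We have
\begin{equation}\label{eq:conj}
g_{t/p}\tau_{p\alpha}D_p=p^\theta g_t\tau_\alpha .
\end{equation}
Passing from $E$ to $D_pE$ preserves $U,V$ and multiplies $b_E$ by $p$, so it preserves criticality. Lemma \ref{l:height} gives
\begin{equation}\label{eq:step}
\phi_t(E,\alpha)=p^{e(E)}\,\frac{j_{D_pE}}{j_E}\,\phi_{t/p}(D_pE,p\alpha).
\end{equation}
Here $j_E/j_{D_pE}$ divides $p^{\dim U}$, and it equals $1$ if $p\nmid j_E$. In particular, for $P<p\le2P$ and $1\le t/2P\le t'\le t/P$,
\begin{equation}\label{eq:lip}
(4P)^{-d}\le\frac{\phi_{t'}(D_pE,p\alpha)}{\phi_t(E,\alpha)}\le(4P)^d.
\end{equation}

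By a \emph{family} we mean a measurable assignment of a finite set of subspaces $\cF(\alpha)$ to each $\alpha\in\RR^R$, such that $\cF(\alpha+a)=\tau_{-a}\cF(\alpha)$ for $a\in\ZZ^R$. Put $\chi_p(E)=0$ if $b_E$ is not in the pencil and $p\nmid\dd(E)$, and put $\chi_p(E)=1$ otherwise.

\begin{lemma}\label{l:descent}
Let $\sigma>0$, and let $\cF,\cF_0$ be families with $D_p\cF(\alpha)\subseteq\cF_0(p\alpha)$ for all $\alpha$. Then
\[
\int_\TT\sum_{\substack{E\in\cF(\alpha)\\p\nmid\dd(E)}}\phi_t(E,\alpha)^\sigma\,d\alpha\le\int_\TT\sum_{E\in\cF_0(\alpha)}\chi_p(E)\,p^{\sigma e(E)-r(E)}\phi_{t/p}(E,\alpha)^\sigma\,d\alpha.
\]
\end{lemma}

\begin{proof}
Write $p\alpha=\alpha_0+a$, with $\alpha_0\in[0,1)^R$ and $a\in\{0,\dots,p-1\}^R$, so that $d\alpha=p^{-R}d\alpha_0$. A subspace $E$ on the left gives $E_0=\tau_aD_pE\in\cF_0(\alpha_0)$. By \eqref{eq:step} we have $\phi_t(E,\alpha)=p^{e(E)}\phi_{t/p}(E_0,\alpha_0)$. Moreover,
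\[
b_{E_0}=pb_E-a\cdot B\equiv-a\cdot B\pmod p
\]
on $U_\ZZ\times V_\ZZ$. Given $\alpha_0$ and $E_0$, the vector $a$ determines $E$. By Lemma \ref{l:disc}, at most $p^{R-r(E_0)}$ vectors $a$ can occur, and none can occur if $\chi_p(E_0)=0$.
\end{proof}

Let $r$ be the value of $r(E)$ for some critical $E$. Write $\psi$, $\psi_{\ge r}$ and $\psi_{<r}$ for the maximum of the $\psi_{r'}$ over all $r'$, over $r'\ge r$ and over $r'<r$, where an empty maximum is $0$. Put
\[
\cS_r(t)=\{\psi_{\ge r}>\psi_{<r}\},\qquad\cI_r(t,\delta)=\{t^{-\delta}\psi_{<r}\le\psi_{\ge r}\le t^\delta\psi_{<r}\}.
\]

\begin{proposition}\label{p:margulis}
Suppose that $\mm_t(\cI_r(t,\delta))\ll t^{-\delta}$ for some $\delta\in(0,1]$. Let $0\le\eta\le\min\{\gamma/4,\delta\}/d$ and $\mu=\lambda-\eta(\lambda+r)$. Then
\[
\int_{\cS_r(t)}\phi_t(\alpha)^{1-\eta}\,d\alpha\ll t^\mu(\log2t)^C,
\]
where the constants may also depend on $\delta$.
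\end{proposition}

For the least value of $r$ we have $\cS_r(t)=\TT$ and $\cI_r(t,\delta)=\emptyset$. Thus Theorem \ref{thm:log} follows on taking $\eta=0$.

\begin{proof}
Put $\sigma=1-\eta\ge\frac12$. Since $\lambda+r\le d$, we have $\mu\ge\lambda-\min\{\gamma/4,\delta\}$. We prove the bound at a large value $t_0$, and set
\[
\cL=\log t_0,\qquad P=\cL^{6/\gamma},\qquad Q=(4P)^{8d}.
\]
Following \cite{EMM}, put $\phi_t^*(E,\alpha)=Q^{-k(d-k)}\phi_t(E,\alpha)$ for $k=\dim E$, and let $\phi_t^*(\alpha)$ be its maximum over $E$. Define
\[
\cF_t(\alpha)=\{E:\phi^*_t(E,\alpha)\ge Q^{-1/2}\phi_t^*(\alpha)\},\qquad F_t(\alpha)=\sum_{E\in\cF_t(\alpha)}\phi_t^*(E,\alpha)^\sigma.
\]
If neither of $E,E'$ contains the other, then \eqref{eq:submod} gives
\[
\phi_t^*(E\cap E',\alpha)\,\phi_t^*(E+E',\alpha)\ge Q^2\phi_t^*(E,\alpha)\,\phi_t^*(E',\alpha).
\]
Hence $\cF_t(\alpha)$ is a chain, and so it has at most $d+1$ members. In particular $F_t\ll\phi_t^\sigma\le Q^{d^2}F_t$. It therefore suffices to prove that $I(t)=t^{-\mu}\int_{\cS_r(t)}F_t$ satisfies $I(t_0)\ll\cL^C$.

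For $t\le Q^{d^2/\delta}$, the trivial bound gives $I(t)\ll\cL^C$. For $Q^{d^2/\delta}<t\le t_0$ we shall show that
\begin{equation}\label{eq:rec}
I(t)\le\bigl(1+O(1/\cL)\bigr)\sup_{t/2P\le t'\le t/P}I(t')+O(1).
\end{equation}
The result follows on iterating this at most $\cL$ times.

The set $\cI_r(t,\delta)$ contributes $O(1)$ to $I(t)$, since $\phi_t^\sigma\le\phi_t$. Let $\alpha$ be any other point of $\cS_r(t)$, so that $\psi_{\ge r}>t^\delta\psi_{<r}$. Every critical $E\in\cF_t(\alpha)$ then has $r(E)\ge r$. By \eqref{eq:lip} we have $p\alpha\in\cS_r(t')$ for all primes $p\in(P,2P]$ and all $t'$ as in \eqref{eq:rec}.

At the cost of a factor $1+O(1/\cL)$, we may restrict the sum $F_t(\alpha)$ to those $E$ with $\phi_t^*(E,\alpha)\ge Q^{-1/4}\phi_t^*(\alpha)$. These satisfy $D_pE\in\cF_{t'}(p\alpha)$, again by \eqref{eq:lip}. For $E$ in any of the chains under consideration, \eqref{eq:discsize} gives $\log\dd(E)\ll\cL$. The proportion of primes in $(P,2P]$ dividing $\dd(E)$ is thus $O(P^{-3/4})$. At the cost of another factor $1+O(1/\cL)$, we may average over $p$ and keep only the terms with $p\nmid\dd(E)$.

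We now apply Lemma \ref{l:descent} in each dimension. A critical $E$ with $r(E)\ge r$ has $\sigma e(E)-r(E)\le\mu$. These terms therefore contribute at most the average of $I(t/p)$. For the other terms we take $\cF_0(\alpha)$ to consist of the non-critical members of $\cF_{t/P}(\alpha)$ when $\alpha\in\cS_r(t/P)$, and we note that $\phi_{t/p}\asymp\phi_{t/P}$. If $(U_E,V_E)$ is not maximal, then $\sigma e(E)-r(E)\le\mu-3\gamma/4$. If it is maximal, then $\sigma e(E)-r(E)\le\mu+\gamma/4$, and $\chi_p(E)=0$ for all but a proportion $O(P^{-3/4})$ of the primes. These terms therefore contribute $O(P^{-\gamma/2}I(t/P))$. This proves \eqref{eq:rec}.
\end{proof}

Our next task is to show that $\phi_t$ is usually comparable to $\psi$. Put $\mm^*(t)=\sup_{1\le t'\le t}\mm_{t'}(\TT)$, and let $0<\kappa\le\min\{\gamma,\frac12\}$ be a constant. Let $\cX(t,P)$ be the set of $\alpha$ for which there is an $E$ with $\phi_t(E,\alpha)\ge P^{-3d}\phi_t(\alpha)$, such that $\dd(E)$ is divisible by more than a proportion $P^{-\kappa}$ of the primes in $(P,2P]$. Put $L=12(d+1)/\kappa$. Given $K$, write $K_j=K^{L^j}$ and $K^*=K_{d+1}$.

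\begin{lemma}\label{l:gap}
Let $K$ be large, with $K^*\le t$, and let $\cS\subseteq\TT$ be a set on which $\phi_t>K^*\psi$. Write $\cS_P$ for the union of the sets $p\cS$, over primes $p\in(P,2P]$. Then
\[
\mm_t(\cS)\ll\frac{\mm^*(t)}K+K^*\sum_P\Bigl(\mm_t\bigl(\cS\cap\cX(t,P)\bigr)+\mm_{t/P}\bigl(\cS_P\cap\cX(t/P,P)\bigr)\Bigr),
\]
where $P$ runs over the values $K_{j+1}^{1/2}$ for $0\le j\le d$.
\end{lemma}

\begin{proof}
For each $\alpha$ there is a $j\in\{0,\dots,d\}$ such that $\Lambda_t(\alpha)$ has no successive minimum in $(K_{j+1}^{-1},K_j^{-1}]$. We may assume that the same $j$ works throughout $\cS$, and we put $P=K_{j+1}^{1/2}$. Let $E(\alpha)\subseteq\QQ^d$ be spanned by the integer vectors whose images in $\Lambda_t(\alpha)$ have length at most $K_{j+1}^{-1}$. Then $\phi_t(\alpha)\ll K_j^d\phi_t(E(\alpha),\alpha)$, so $E(\alpha)$ is not critical.

Similarly, let $E^\flat(\alpha')$ be spanned by the integer vectors whose images in $\Lambda_{t/P}(\alpha')$ have length at most $4P^\theta/K_{j+1}$. By \eqref{eq:conj},
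\[
p^\theta\Lambda_t(\alpha)\subseteq\Lambda_{t/p}(p\alpha)\subseteq p^{\theta-1}\Lambda_t(\alpha).
\]
Since $16PK_j<K_{j+1}$, it follows that $D_pE(\alpha)=E^\flat(p\alpha)$ for $\alpha\in\cS$ and $p\in(P,2P]$. Hence on $\cS_P$ the subspace $E^\flat$ is not critical. By \eqref{eq:lip}, it satisfies $\phi_{t/P}(E^\flat,\cdot)\ge P^{-3d}\phi_{t/P}$.

For $\alpha\in\cS\setminus\cX(t,P)$, at least half of the primes do not divide $\dd(E(\alpha))$. We apply Lemma \ref{l:descent} with $\sigma=1$ and average over $p$. The average of $\chi_p(E^\flat)p^{e(E^\flat)-r(E^\flat)}$ is always $O(P^\lambda)$, and it is $O(P^{\lambda-\kappa})$ outside $\cX(t/P,P)$. Thus
\[
\mm_t\bigl(\cS\setminus\cX(t,P)\bigr)\ll K_j^d\Bigl(P^{-\kappa}\mm^*(t)+\mm_{t/P}\bigl(\cS_P\cap\cX(t/P,P)\bigr)\Bigr).
\]
This suffices, since $K_j^dP^{-\kappa}\le1/K$.
\end{proof}

If $K^*=t^\eps$ and $t$ is large, then the sets $\cX$ are empty by \eqref{eq:discsize}. Combining this with Theorem \ref{thm:log}, we find that for each $\eps\in(0,1)$ there is a $c(\eps)>0$ such that
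\begin{equation}\label{eq:noncrit}
\mm_t\{\phi_t>t^\eps\psi\}\ll_\eps t^{-c(\eps)}.
\end{equation}

From now on we assume that $(B,\theta)$ is not resonant. The next result plays the part of the convergence of the singular series and singular integral.

\begin{lemma}\label{l:series}
There is an $\eta\in(0,1)$ such that $\Sigma_r(h)\ll h^{1-\eta}$ for all $r$. Consequently, for all $t,K\ge1$ and $h\ge2$,
\begin{equation}\label{eq:tall}
\mm_t\{\alpha:\phi_t(\alpha)\le K\psi_r(\alpha),\ \alpha\notin\cN_r(t,h)\}\ll Kh^{-\eta}.
\end{equation}
\end{lemma}

\begin{proof}
For a given $r$, the bound \eqref{eq:tall} follows from the bound for $\Sigma_r$. Indeed, by Lemma \ref{l:tubes} the set $\cN_r(t,2h')\setminus\cN_r(t,h')$ contributes at most $K\Sigma_r(2h')/h'$, and we sum over $h'=2^ih$. We argue by induction on $r$, so we may assume \eqref{eq:tall} for all $r'<r$, with some exponent $\eta$.

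We first verify the hypothesis of Proposition \ref{p:margulis}. Let $0<\delta\le\eps$ be small and let $\alpha\in\cI_r(t,\delta)$. By \eqref{eq:noncrit}, apart from a set of mass $O(t^{-c(\eps)})$, we have $\phi_t\le t^{2\eps}\psi_{r'}$, where $r'<r$ is such that $\psi_{r'}=\psi_{<r}$. Put $h=t^{3\eps/\eta}$. By \eqref{eq:tall}, apart from a further set of mass $O(t^{-\eps})$, we have $\alpha\in\cN_{r'}(t,h)$. It follows that
\[
\psi_{\ge r}(\alpha)\ge t^{\lambda+r'}/h^2\quad\text{and}\quad\phi_t(\alpha)\le t^{\lambda+r'+2\eps}.
\]
By Lemma \ref{l:nonres}, applied with $h^2$, these $\alpha$ have mass $O(t^{C\eps/\eta-c})$. Choosing first $\eps$ and then $\delta$ small enough, we obtain $\mm_t(\cI_r(t,\delta))\ll t^{-\delta}$.

Let $\eta'>0$ be admissible in Proposition \ref{p:margulis}, and now let $h\ge2$ be arbitrary. On $\cN_r(t,h)$ we have $\phi_t\ge\psi_{\ge r}\ge t^{\lambda+r}/h$. The part of this set in $\cS_r(t)$ therefore has measure $O(h^{1-\eta'}t^{-r}(\log2t)^C)$, and the part in $\cI_r(t,\delta)$ has measure $O(ht^{-r-\delta})$. On the remainder we have $\phi_t\ge t^{\lambda+r+\delta}/h$, so by Theorem \ref{thm:log} it has measure $O(ht^{-r-\delta}(\log2t)^C)$. Taking $t$ to be a large fixed power of $h$ in Lemma \ref{l:tubes}, we conclude that $\Sigma_r(h)\ll h^{1-\eta'/2}$. This completes the induction, after decreasing $\eta$.
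\end{proof}

To remove the remaining logarithms we must descend by primes that may be much smaller than $\log t$. The following lemma replaces \eqref{eq:discsize} for this purpose.

\begin{lemma}\label{l:few}
The constant $\kappa$ can be chosen so that the following holds. For each $\eps_1>0$ there is an $\eps_2>0$ such that, if $2\le h\le t^{\eps_2}$ and $h^{\eps_1}\le P\le h^{1/(3d)}$, then
\[
\mm_t\bigl(\{\hh_t\le h\}\cap\cX(t,P)\bigr)\ll_{\eps_1}h^{-1}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:low} and Lemma \ref{l:tubes} we may assume that $h$ is large. For $\alpha$ in the set, take $r$ as in \eqref{eq:low} and $E$ as in the definition of $\cX(t,P)$. Then $\phi_t(E,\alpha)\ge t^{\lambda+r}/h^2$, so we have the vector $\xi$ of \eqref{eq:twist}. If $G$ is the form attached to $E$ in Lemma \ref{l:disc}, then $G(\xi)$ is a non-zero multiple of $\dd(E)$. Hence $\xi^{\otimes D}$ lies in no subspace annihilated by $G$.

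Apply Lemma \ref{l:nonconc} to each of the finitely many forms $G$. For a given $q\le t^c$, the $\alpha$ for which $q\mid\dd(E)$ have mass $O(h^Cq^{-c_0})$, for some constant $c_0>0$. We choose $\kappa=\min\{\gamma,\frac12,c_0/2\}$.

Now average over the products $q$ of $J$ distinct primes in $(P,2P]$. These satisfy $q\le t^c$ if $\eps_2$ is small in terms of $J$. Each $\alpha$ in our set is counted for a proportion $\gg_JP^{-\kappa J}$ of them. The mass is therefore $\ll_Jh^CP^{(\kappa-c_0)J}\le h^{C-\eps_1\kappa J}$, and we take $J$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
Let $\eta$ and $\kappa$ be as in Lemmas \ref{l:series} and \ref{l:few}. Suppose that $h$ is large and that $h\le t^\eps$, for a small constant $\eps>0$. Put $\cT=\{h<\hh_t\le2h\}$, and define $K$ by $K^*=h^{\eta/(6d)}$.

If $\alpha\in\cT$ and $\phi_t\le K^*\psi$, then a critical $E$ attaining $\psi$ must have $H_t(E,\alpha)>h$. By \eqref{eq:tall}, these $\alpha$ have mass $O(K^*h^{-\eta})$. We apply Lemma \ref{l:gap} to the remaining set $\cS\subseteq\cT$. Each $P$ that occurs satisfies $K\le P\le K^*$. We have $\hh_t\le h^2$ on $\cS$, and $\hh_{t/P}\le h^2$ on $\cS_P$ by Lemma \ref{l:height} and \eqref{eq:lip}. If $\eps$ is small enough, Lemma \ref{l:few} shows that the terms involving $\cX$ contribute $O(K^*h^{-2})$. Altogether,
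\[
\mm_t(\cT)\ll h^{-c}\bigl(1+\mm^*(t)\bigr).
\]

Next suppose that $\hh_t(\alpha)>t^\eps$. Either $\phi_t>t^{\eps\eta/2}\psi$, or else \eqref{eq:tall} applies with $K=t^{\eps\eta/2}$ and $h=t^\eps$. In view of \eqref{eq:noncrit}, these $\alpha$ have mass $O(t^{-c})$. Summing over dyadic ranges, we deduce that for all large $h$ and all $t$,
\begin{equation}\label{eq:final}
\mm_t\{\hh_t>h\}\ll h^{-c}\bigl(1+\mm^*(t)\bigr)+t^{-c}.
\end{equation}
On the other hand, \eqref{eq:low} and Lemma \ref{l:tubes} give $\mm_t\{\hh_t\le h\}\le h\sum_r\Sigma_r(h)$. Fixing a sufficiently large $h$, we obtain $\mm_t(\TT)\le\frac12\mm^*(t)+O(1)$ for all $t$. Since $\mm^*(t)$ is finite and non-decreasing, it follows that $\mm^*(t)\ll1$. Substituting this into \eqref{eq:final} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABRS} M. Aka, E. Breuillard, L. Rosenzweig and N. de Saxc\'e, Diophantine approximation on matrices and Lie groups. \emph{Geom. Funct. Anal.} \textbf{28} (2018), 1--57.

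\bibitem{BSW} T. Browning, W. Sawin and V. Y. Wang, Pairs of commuting integer matrices. ({\tt arXiv:2409.01920})

\bibitem{Cas} J. W. S. Cassels, \emph{An Introduction to the Geometry of Numbers}. Springer-Verlag, 1959.

\bibitem{CM} J. Chapman and A. Mudgal, On commuting integer matrices. ({\tt arXiv:2504.15839})

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. \emph{Ann. of Math.} \textbf{147} (1998), 93--141.

\bibitem{Hoch} L. Hochfilzer, Systems of bihomogeneous forms of small bidegree. ({\tt arXiv:2305.16159})

\bibitem{KY} W. Kim and K. Yeon, On systems of quadratic forms in many variables. \emph{Preprint}, 2026. ({\tt arXiv:2611.40098})

\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, Flows on homogeneous spaces and Diophantine approximation on manifolds. \emph{Ann. of Math.} \textbf{148} (1998), 339--360.

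\bibitem{LSZ} C. Luo, X. Song and Y. Zeng, Commuting pairs in lattices of reductive Lie algebras. \emph{Preprint}, 2026. ({\tt arXiv:2611.17568})

\bibitem{MS} S. Mozes and N. Shah, On the space of ergodic invariant measures of unipotent flows. \emph{Ergodic Theory Dynam. Systems} \textbf{15} (1995), 149--159.

\bibitem{RM} S. L. Rydin Myerson, Quadratic forms and systems of forms in many variables. \emph{Invent. Math.} \textbf{213} (2018), 205--235.

\bibitem{Sch} D. Schindler, Bihomogeneous forms in many variables. \emph{J. Th\'eor. Nombres Bordeaux} \textbf{26} (2014), 483--506.

\bibitem{Shah} N. A. Shah, Uniformly distributed orbits of certain flows on homogeneous spaces. \emph{Math. Ann.} \textbf{289} (1991), 315--334.

\end{thebibliography}

\end{document}
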